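# On Expansions and Formality in Positive Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the configuration space of $n\ge4$ points in the plane is not formal over any field of positive characteristic. This was known in characteristic $2$. As in Bar-Natan's treatment of associators, we study isomorphisms between a completed group algebra and its graded model. We show that they obey part of an axiom that was not imposed on them. The same argument determines which complements of line arrangements are formal in characteristic $p$. It also shows that the mod $p$ Galois cohomology of $\mathbb C(x,y)$ is not formal, for any prime $p$.

## 1. Introduction

### 1.1. Reminders about formality

A space $X$ is *formal* over a field $k$ if its cochain algebra $C^*(X;k)$ is joined to its cohomology algebra by a chain of quasi-isomorphisms of associative differential graded algebras (dgas). The same definition, with continuous cochains, applies to profinite groups.

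A classical example is the space $\mathrm{Conf}_n$ of $n$ distinct labelled points in $\mathbb C$. Arnol'd [Arn] showed that the forms $d\log(z_i-z_j)$ generate a copy of its cohomology, and Brieskorn [Br] extended this to complements of all complex hyperplane arrangements. On the fundamental group, formality gives the Kohno isomorphism [Ko] between the completed group algebra of the pure braid group $P_n$ and the completed algebra of horizontal chord diagrams.

These arguments need characteristic $0$, and much less is known in characteristic $p$. For each odd $p$, Matei [Ma] found an arrangement, depending on $p$, with a non-vanishing triple Massey product over $\mathbb F_p$. Salvatore [Sa] computed an obstruction class which shows that $\mathrm{Conf}_n$ is not formal over $\mathbb F_2$ for $n\ge4$. In the other direction, Cirici and Horel [CH] used Frobenius weights to obtain partial formality in a range that grows with $p$. As far as we know, the formality of $\mathrm{Conf}_n$ for $n\geq 4$ has remained open at every odd prime.

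Hopkins and Wickelgren [HW] raised the parallel question for absolute Galois groups. Positselski [Po] gave counterexamples among local fields, and asked what happens when all $p$-power roots of unity are present. Merkurjev and Scavia [MS] answered him by building, over any field of characteristic $\ne p$, an extension that is not formal. Their construction does not decide the question for a given field such as $\mathbb C(x,y)$.

### 1.2. What is done here

We prove the following.

- Over any field of characteristic $p>0$, the space $\mathrm{Conf}_n$ is formal if and only if $n\le3$. For $n\ge4$ the Kohno isomorphism exists up to degree $p$ and no further.
- For any arrangement, the analogue of the Kohno isomorphism exists in characteristic $p$ if and only if a certain incidence graph is a forest. For lines in $\mathbb{CP}^2$ this is also the exact condition for formality. The answer is the same for all $p$.
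- A function field over an algebraically closed field of characteristic $\neq p$ has formal mod $p$ Galois cohomology if and only if its transcendence degree is at most $1$.
- A smooth variety whose pencils are linearly dependent in $H^1$ is non-formal at all but finitely many primes.

We share our starting point, the Kohno isomorphism, with [BN], which works over $\mathbb Q$-algebras throughout. There an associator is a Kohno isomorphism that also respects cabling, strand removal and the coproduct. This makes the symmetries of either side act on the set of solutions. The decisive step is then to show that one of the axioms follows from the others. Our argument has a loosely similar step:

**Principle 1.** *An isomorphism that is only required to respect products may be forced, by the relations in the group, to respect part of the coproduct as well.*

A series $\varphi(s)=1+s+\cdots$ is group-like when $\varphi(a+b)=\varphi(a)\varphi(b)$, and no such series exists in characteristic $p$. So even a small part of the coproduct axiom gives a contradiction.

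Section 2 defines the isomorphisms in question, called *expansions*, and Section 3 shows that formality produces one. Section 4 makes Principle 1 precise and applies it to arrangements. Section 5 applies it to fields and to pencils. Section 6 supplies the existence statements which make the results sharp.

We do not treat configuration spaces of $\mathbb R^d$ for $d\ge3$. For an arrangement of rank at least $4$ whose graph is a forest, we construct an expansion but do not decide formality.

### 1.3. Acknowledgement of sources

Lemma 3.2 is the usual invariance of Maurer–Cartan elements, as in [GM]. The comparison of characters with cohomology classes is modelled on the tangent cone theorem of [DPS1] in characteristic $0$. The use of commuting elements to control inertia goes back to Bogomolov; see [BT]. The eigenvalue argument of Proposition 6.3 is of the kind used in [APS, CH], and we claim no novelty for it.

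## 2. Basic definitions

Throughout, $k$ is a field of characteristic $p>0$. We treat two situations together.

- $X$ is a path-connected pointed space, $G=\pi_1(X)$, and $C$ is the algebra of singular cochains of $X$.
- $X=G$ is a profinite group, and $C$ is its algebra of continuous inhomogeneous cochains.

Coefficients are in $k$, and $H^*$ denotes the cohomology of $C$. Thus $H^1$ is the space of (continuous) homomorphisms $G\to k$.

### 2.1. The graded model and expansions

**Definition 2.1.** Let $N_n\subset(H^1)^{\otimes n}$ be the space of tensors killed by the cup product on every pair of adjacent factors. In particular $N_0=k$ and $N_1=H^1$. The inclusions $N_{i+j}\subset N_i\otimes N_j$ make the duals $A_n=N_n^*$ into a graded algebra $A$. Put $\hat A=\prod_nA_n$. Evaluation at $g\in G$ is an element $[g]\in A_1$.

If $H^1$ and $H^2$ are finite-dimensional, then $A$ is the tensor algebra on $H_1$ modulo the image of the map $q:H_2\to H_1\otimes H_1$ dual to the cup product.

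**Definition 2.2.** An *expansion of degree $m$* is a homomorphism $Z:G\to(A/A_{>m})^\times$ with
$$Z(g)=1+[g]+(\text{higher terms}).$$
For profinite $G$ we require $g\mapsto\langle Z(g),\nu\rangle$ to be locally constant for each $\nu\in N_n$ with $n\le m$. We allow $m=\infty$, with target $\hat A^\times$, and then say simply *expansion*.

**Example 2.3.** For $X=\mathrm{Conf}_n$, the algebra $A$ has generators $t^{ij}=t^{ji}$ and relations $[t^{ij},t^{kl}]=0$ and $[t^{jk},t^{ij}+t^{ik}]=0$, for distinct indices. Let $I\subset kP_n$ be the augmentation ideal. The natural map $A\to\bigoplus_jI^j/I^{j+1}$ is an isomorphism. Indeed this holds over $\mathbb Z$, with both sides torsion-free [Hu, Pa]. So an expansion of degree $m$ is the same thing as a truncated Kohno isomorphism $kP_n/I^{m+1}\to A/A_{>m}$ that is the identity in degree $1$.

### 2.2. Evaluating an expansion

Let $B$ be a graded algebra with $B_0=k$ and finite-dimensional pieces. Suppose that $\alpha\in H^1\otimes B_1$ satisfies $\alpha\cup\alpha=0$ in $H^2\otimes B_2$. After multiplying its factors in $B$, the tensor $\alpha^{\otimes n}$ lies in $N_n\otimes B_n$. Pairing with these tensors gives a graded algebra map $A\to B$ that sends $[g]$ to $\alpha(g)$. An expansion of degree $m$ therefore gives a homomorphism
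$$Z_\alpha:G\to(B/B_{>m})^\times,\qquad Z_\alpha(g)=1+\alpha(g)+\cdots,$$
with values in the completion $\hat B$ if $m=\infty$. This construction commutes with graded algebra maps $B\to B'$. In the profinite case every finite truncation of $Z_\alpha$ is locally constant.

In all our applications,
$$u\cup u=0\quad\text{for all }u\in H^1.\tag{1}$$
This is automatic for odd $p$. Under (1), let $S$ be a polynomial ring on finitely many variables of degree $1$. Every $v\in H^1\otimes S_1$ satisfies $v\cup v=0$, and we write $\chi_v$ for the character $Z_v$. Note that $\chi_0=1$.

If $Z$ respected coproducts we would have $\chi_{v+v'}=\chi_v\chi_{v'}$. Definition 2.2 does not ask for this.

## 3. Formality and expansions

**Proposition 3.1.** *If $X$ is formal over $k$, it has an expansion.*

We first need a lemma. For a dga $D$, the space $\prod_n\operatorname{Hom}(N_n,D)$ is a dga under convolution, and we call $n$ the *weight*. A *twisting cochain in $D$* is an element $\tau$ of this dga, of degree $1$ and with no weight $0$ part, such that $d\tau+\tau^2=0$. Its weight $1$ part induces a map $\bar\tau:N_1\to H^1(D)$.

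**Lemma 3.2.** *Let $f:D'\to D$ be a quasi-isomorphism and $\tau$ a twisting cochain in $D$. There is a twisting cochain $\sigma$ in $D'$ with $f_*\bar\sigma=\bar\tau$.*

*Proof.* We construct $\sigma$, together with an element $h=1+\cdots$ of degree $0$ with values in $D$, so that
$$E_1=d\sigma+\sigma^2\qquad\text{and}\qquad E_2=dh+\tau h-h\,f\sigma$$
both vanish. Start with $\sigma=0$ and $h=1$. Suppose that $E_1$ and $E_2$ vanish in weights below $n$, and let $e_1,e_2$ be their parts of weight $n$. Differentiating gives
$$dE_1=E_1\sigma-\sigma E_1,\qquad dE_2=-\tau E_2-E_2\,f\sigma-h\,fE_1.$$
Hence $de_1=0$ and $de_2=-fe_1$. The map induced by $f$ on $\operatorname{Hom}(N_n,-)$ is a quasi-isomorphism, so there are $s$ and $c$ of weight $n$ with $ds=-e_1$ and $dc-fs=-e_2$. Replacing $(\sigma,h)$ by $(\sigma+s,h+c)$ removes both errors in weight $n$.

In the limit $E_1=E_2=0$. The weight $1$ part of $E_2=0$ says that $f_*\bar\sigma=\bar\tau$. $\square$

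*Proof of Proposition 3.1.* The identity map $N_1\to H^1$ is a twisting cochain in $H^*$. Move it along the chain of quasi-isomorphisms, by composition or by Lemma 3.2 according to the direction of each arrow. After composing the chain with an automorphism of $H^*$, we may assume that it induces the identity on cohomology. We obtain a twisting cochain $\tau$ in $C$ with $\bar\tau=\mathrm{id}$.

On a $2$-simplex with edges $\gamma_{01},\gamma_{12},\gamma_{02}$, the equation $d\tau+\tau^2=0$ reads
$$(1+\tau(\gamma_{01}))(1+\tau(\gamma_{12}))=1+\tau(\gamma_{02})\quad\text{in }\hat A.$$
So $Z=1+\tau$, evaluated on based loops, is an expansion. For a profinite group, use the same formula with $g,g',gg'$ in place of the three edges. $\square$

## 4. The main theorem

### 4.1. The statement, its consequences, and a first reduction

Let $\mathcal L$ be a finite non-empty set of linear hyperplanes in $\mathbb C^N$, and let $M$ be their complement. A *multiple flat* is a subspace of codimension $2$ contained in at least three members of $\mathcal L$. Let $\Gamma(\mathcal L)$ be the bipartite graph whose vertices are the hyperplanes and the multiple flats, with an edge for each inclusion.

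**Theorem 1.** *Let $k$ be any field of characteristic $p>0$.*

**(a)** (Proof in Section 4.4.) *If $\Gamma(\mathcal L)$ contains a cycle, then $M$ has no expansion of degree $p+1$, and $M$ is not formal over $k$.*

**(b)** (Proof in Section 6.) *If $\Gamma(\mathcal L)$ is a forest, then $M$ has an expansion.*

**Corollary 4.1.** *The space $\mathrm{Conf}_n$ is formal over $k$ if and only if $n\le3$. For $n\ge4$ it has an expansion of degree $m$ if and only if $m\le p$.*

*Proof.* Write $L_{ij}=\{z_i=z_j\}$ and $Y_{ijl}=\{z_i=z_j=z_l\}$. For $n\ge4$ the graph contains the cycle
$$L_{12},\ Y_{123},\ L_{13},\ Y_{134},\ L_{14},\ Y_{124},$$
so (a) applies. An expansion of degree $p$ is given by Proposition 6.3. For $n\le3$ the graph is a forest and the cohomology vanishes above degree $2$, so (b) and Proposition 6.2 give formality. $\square$

**Corollary 4.2.** *The complement $U$ of a non-empty arrangement of lines in $\mathbb{CP}^2$ is formal over $k$ if and only if the incidence graph of its lines and its points of multiplicity at least $3$ is a forest.*

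*Proof.* The corresponding arrangement in $\mathbb C^3$ has complement $U\times\mathbb C^\times$. If $U$ is formal, so is this product, by the Eilenberg–Zilber theorem, and (a) excludes a cycle. Conversely, suppose that the graph is a forest. The proof of (b) gives an expansion for $U$. Since $U$ is an affine surface, Proposition 6.2 applies. $\square$

By Proposition 3.1, the second assertion of Theorem 1(a) follows from the first. So it is enough to bound the degree of an expansion.

### 4.2. A second reduction

In this subsection and the next, $X$ is arbitrary subject to (1), and $Z$ is an expansion of degree $m\le\infty$. The sign $\equiv$ means equality modulo terms of degree $\ge m$, and plain equality if $m=\infty$.

**Definition 4.3.** Let $g\in G$ and $u,u'\in H^1$. In the two conditions below, $S$ ranges over all polynomial rings, $v$ over $H^1\otimes S_1$, and $\ell,\ell'$ over $S_1$.

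- The class $u$ is *inert at $g$* if always $\chi_{v+\ell u}(g)\equiv\chi_v(g)$.
- The classes $u$ and $u'$ are *separated at $g$* if always $\delta(g)\equiv1$, where $\delta$ is the character
$$\delta=\frac{\chi_{v+\ell u+\ell'u'}\ \chi_v}{\chi_{v+\ell u}\ \chi_{v+\ell'u'}}.\tag{2}$$

Separation is the part of the coproduct axiom referred to in Principle 1. It says that the value of $\chi_{v+\ell u}/\chi_v$ at $g$ is unchanged when $v$ is translated by $\ell'u'$. Since translations can be composed, the classes separated from $u$ at $g$ form a subspace. So do the classes inert at $g$. A class that is inert at $g$ is separated at $g$ from every class.

**Lemma 4.4.** *If $u(g)\ne0$ and $u$ is separated from itself at $g$, then $m\le p$.*

*Proof.* Put $\varphi(s)=\chi_{su}(g)=1+u(g)s+\cdots$. By naturality, $\chi_{\ell u}(g)=\varphi(\ell)$ for every linear form $\ell$. Taking $v=0$ in (2) gives $\varphi(a+b)\equiv\varphi(a)\varphi(b)$. Hence $\varphi(s)^p\equiv\varphi(ps)=1$. But $\varphi(s)^p=1+u(g)^ps^p+\cdots$, so $p\ge m$. $\square$

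### 4.3. A noncommutative interlude

Inertness is a statement about commuting variables. To prove it, we temporarily introduce two variables that do not commute.

**Proposition 4.5.** *Let $u,u'\in H^1$ satisfy $u\cup u'=0$. Let $g,y,y'\in G$ be such that every $Z_\alpha$ kills the commutators of $g$ with $y$ and with $y'$, and*
$$\det\begin{pmatrix}u(y)&u'(y)\\u(y')&u'(y')\end{pmatrix}\ne0.\tag{3}$$
*Then $u$ is inert at $g$.*

*Proof.* By truncating, we may assume that $m$ is finite. Given $S$ and $v$, let $B=S\langle a,b\rangle$ be the free associative $S$-algebra on two generators of degree $1$, and put
$$\alpha=v+ua+u'b.$$
All cup products among $u$ and $u'$ vanish. The terms of $\alpha\cup\alpha$ that involve $v$ cancel, because $S$ is central and the cup product on $H^1$ is alternating. So $\alpha\cup\alpha=0$.

By (3), the space $B_1$ is spanned by $S_1$, $\alpha(y)$ and $\alpha(y')$. Hence $B/B_{>m}$ is generated by $S$, $Z_\alpha(y)$ and $Z_\alpha(y')$. The element $Z_\alpha(g)$ commutes with all of these, so it is central in $B/B_{>m}$.

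Its homogeneous parts of degree less than $m$ therefore commute with $a$ and $b$ in $B$. The centre of $B$ is $S$, so these parts lie in $S$. Consequently they have the same image under the two $S$-algebra maps $B\to S$ given by $(a,b)\mapsto(\ell,0)$ and $(a,b)\mapsto(0,0)$. These maps send $Z_\alpha(g)$ to $\chi_{v+\ell u}(g)$ and $\chi_v(g)$ respectively. $\square$

### 4.4. Proof of the obstruction

Now take $X=M$. Choose a meridian $x_L\in G$ for each $L\in\mathcal L$. The meridians form a basis of $H_1(M;\mathbb Z)$. The dual classes $e_L\in H^1$ are pulled back from $\mathbb C^\times$, so they square to zero and (1) holds. The orbit of the base point under the unit scalars is a central element $z\in G$. Its homology class is the sum of all the meridians.

**Lemma 4.6.** *Let $L_1\ne L_2$ be members of $\mathcal L$ containing a multiple flat $Y$. Then $u=e_{L_1}-e_{L_2}$ is inert at $z$, and at $x_L$ for every $L$ not containing $Y$.*

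*Proof.* Choose a third hyperplane $L_3\supset Y$ in $\mathcal L$ and put $u'=e_{L_1}-e_{L_3}$. Both $u$ and $u'$ are pulled back from the line $\mathbb P(\mathbb C^N/Y)$ with three points removed. Hence $u\cup u'=0$. For $z$, apply Proposition 4.5 with $y=x_{L_2}$ and $y'=x_{L_3}$.

Now let $L\not\supset Y$ and $j\in\{2,3\}$. Near a general point of $L\cap L_j$, the space $M$ is the product of a ball with the complement of some lines through the origin in a ball of $\mathbb C^2$. The fundamental group of this neighbourhood contains a meridian of $L$. It also contains a central element whose homology class is the sum of the meridians of all hyperplanes containing $L\cap L_j$. All meridians of $L$ are conjugate in $G$, so some $y_j\in G$ with this homology class commutes with $x_L$.

Among $L_1,L_2,L_3$, only $L_j$ contains $L\cap L_j$, since otherwise $L\cap L_j=Y$. So for $(y,y')=(y_2,y_3)$ the matrix in (3) is minus the identity, and Proposition 4.5 applies. $\square$

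*Proof of Theorem 1(a).* Let $Z$ be an expansion of degree $m$. Let $L_1,Y_1,\dots,L_r,Y_r$ be a cycle, with $Y_i\subset L_i\cap L_{i+1}$ and indices taken modulo $r$. The classes $u_i=e_{L_i}-e_{L_{i+1}}$ add up to zero.

Fix $j\ne1$ and form any character $\delta$ as in (2) for the pair $u_1,u_j$. By Lemma 4.6, $\delta(x_L)\equiv1$ unless $L$ contains both $Y_1$ and $Y_j$. These are distinct subspaces of codimension $2$, so at most one $L$ contains both. Lemma 4.6 also gives
$$\prod_{L\in\mathcal L}\delta(x_L)=\delta(z)\equiv1.$$
Hence $\delta(x_L)\equiv1$ for every $L$ without exception.

In particular $u_1$ is separated at $x_{L_1}$ from each of $u_2,\dots,u_r$. It is therefore separated there from $-(u_2+\dots+u_r)=u_1$. Since $u_1(x_{L_1})=1$, Lemma 4.4 gives $m\le p$. $\square$

## 5. Two more applications

In this section $k=\mathbb F_p$, and expansions have infinite degree. We will use the fact that the power series in $\hat S$ with constant term $1$ form a torsion-free group.

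### 5.1. Function fields

**Theorem 2.** *Let $F$ be a field of characteristic $\ne p$ that contains all $p$-power roots of unity and has at least four inequivalent discrete valuations. Let $K/F$ be finitely generated of transcendence degree $1$. Then the absolute Galois group of $K$ has no expansion over $\mathbb F_p$. In particular, it is not formal.*

This covers $\mathbb Q(\mu_{p^\infty})(t)$. It also covers every finitely generated extension of transcendence degree $r\ge2$ of a field $F_0\supset\mu_{p^\infty}$ of characteristic $\neq p$: take $F=F_0(t_1,\dots,t_{r-1})$.

**Corollary 5.1.** *Let $K$ be finitely generated over an algebraically closed field of characteristic $\ne p$. Its absolute Galois group is formal over $\mathbb F_p$ if and only if the transcendence degree is at most $1$.*

*Proof.* It remains to treat transcendence degree at most $1$. There $H^n=0$ for $n\ge2$, by Tsen's theorem. All operations on $H^1$ in a minimal $A_\infty$-model take values in $H^2$, so they vanish. $\square$

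We recall some standard facts; see for example [GS]. Let $G$ be the absolute Galois group of $K$, and fix compatible primitive $p^n$-th roots of unity. Kummer theory identifies the continuous characters $G\to\mathbb Z/p^n$ with $K^\times/(K^\times)^{p^n}$. Write $(f)\in H^1$ for the class of $f\in K^\times$. We have $(f)\cup(1-f)=0$ and $(f)\cup(f)=(f)\cup(-1)$. Since $-1$ is a $p$-th power, (1) holds.

Each place $P$ of $K/F$ has a normalized valuation $\operatorname{ord}_P$ and a residue field $\kappa_P$ of finite degree $d_P$ over $F$. Choose inertia and decomposition groups $I_P\subset D_P\subset G$. The tame character $I_P\to\mathbb Z_p(1)$ is onto, and its kernel has order prime to $p$. Choose $x_P\in I_P$ mapping to our generator, so that the Kummer character of $f$ takes the value $\operatorname{ord}_P(f)$ on $x_P$. We need two consequences.

**(i)** The group $D_P$ acts trivially on $\mathbb Z_p(1)$. So $x_P$ commutes with $D_P$ in every finite $p$-group quotient of $G$, and hence under every $Z_\alpha$.

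**(ii)** Principal divisors have degree zero. So for every continuous homomorphism $\psi$ from $G$ to a finite abelian $p$-group, almost all $\psi(x_P)$ are trivial and $\prod_P\psi(x_P)^{d_P}=1$.

**Lemma 5.2.** *For any expansion, if $\operatorname{ord}_P(f)=0$ then $(f)$ is inert at $x_P$.*

*Proof.* Being finite over $F$, the field $\kappa_P$ has four inequivalent normalized discrete valuations $w_1,\dots,w_4$. By weak approximation there is $\bar h\in\kappa_P$ with
$$w_1(\bar h)=w_2(1-\bar h)=w_3(\bar f\bar h)=w_4(1-\bar f\bar h)=1.$$
Lift it to $h\in K$. The valuations $w_1$ and $w_2$ show that $\bar h$ and $1-\bar h$ are independent modulo $p$-th powers. Since $D_P$ surjects onto the absolute Galois group of $\kappa_P$, the classes $(h)$ and $(1-h)$ are linearly independent on $D_P$. So (3) holds for them with some $y,y'\in D_P$.

By (i) and Proposition 4.5, $(h)$ is inert at $x_P$. The same argument with $w_3,w_4$ shows that $(fh)$ is inert at $x_P$. Hence so is their difference $(f)$. $\square$

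*Proof of Theorem 2.* Suppose that there is an expansion. Choose a place $P$ and a function $f$ with $\operatorname{ord}_P(f)=1$. By weak approximation, choose $f'$ with $\operatorname{ord}_P(f')=1$ that is a unit at all other zeros and poles of $f$.

Form any character $\delta$ as in (2) for the pair $(f),(f')$. At each place $Q\ne P$ one of $f,f'$ is a unit, so $\delta(x_Q)=1$ by Lemma 5.2. Applying (ii) to all truncations of $\delta$ gives $\delta(x_P)^{d_P}=1$, and therefore $\delta(x_P)=1$. Thus $(f)$ is separated from $(f')$ at $x_P$.

It is also separated there from $(f/f')$, which is inert by Lemma 5.2. So $(f)$ is separated from itself at $x_P$. As $(f)(x_P)=1$, this contradicts Lemma 4.4. $\square$

### 5.2. Pencils

Let $X$ be a smooth connected quasi-projective complex variety. A *pencil* is a surjective morphism $f:X\to C_f$, with connected general fibre, onto a smooth curve of negative Euler characteristic. Pencils that differ by an isomorphism of the curve are identified.

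Let $T=\operatorname{Hom}(G,\mathbb G_m)$, and let $T_f\subset T$ be the torus of characters that factor through $\pi_1(C_f)$. Let $\Sigma\subset T$ consist of the trivial character and the characters $\psi$ with $H^1(G;\psi)\ne0$. It is a closed set defined over $\mathbb Z$, cut out away from $1$ by minors of a Fox Jacobian. We use the following theorem of Arapura [Ara] and Dimca–Papadima–Suciu [DPS1].

*Over $\mathbb C$, the map $f\mapsto T_f$ is a bijection from the pencils to the positive-dimensional components of $\Sigma$ through $1$. The tangent spaces at $1$ of distinct $T_f$ meet only in $0$.*

**Theorem 3.** *If the sum of the subspaces $f^*H^1(C_f;\mathbb Q)\subset H^1(X;\mathbb Q)$ is not direct, then $X$ is not formal over $\mathbb F_p$, for all but finitely many $p$.*

*Proof.* There are distinct pencils $f_1,\dots,f_r$ and non-zero integral classes $u_i$, pulled back by $f_i$, whose sum is zero. Each curve is either open with $b_1\ge2$ or compact of genus at least $2$. So there is an integral class $u_i'$, also pulled back by $f_i$, which is independent of $u_i$ and satisfies $u_i\cup u_i'=0$.

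For all large $p$ the following statements remain true modulo $p$.

- The classes $u_i$ and $u_i'$ are independent.
- The set $\Sigma$ is the union of the $T_f$ and a closed set that avoids $1$.
- Distinct $T_f$ have finite intersection, and their tangent spaces meet only in $0$.

Take such an odd $p$, and suppose that there is an expansion. We claim that $\psi=\chi_{v+\ell u_i}/\chi_v$ always lies in $T_{f_i}$. We may assume $\ell\neq0$. Take $\alpha=v+u_ia+u_i'b$ as in Proposition 4.5, and substitute into $Z_\alpha$ the matrices
$$a=\begin{pmatrix}\ell&0\\0&0\end{pmatrix},\qquad b=\begin{pmatrix}0&\ell\\0&0\end{pmatrix}.$$
We get an upper triangular representation $\rho$ over $\hat S$, with diagonal entries $\chi_{v+\ell u_i}$ and $\chi_v$.

In degree $2$, the upper right entry of $\rho(y)\rho(y')-\rho(y')\rho(y)$ is $\ell^2$ times the determinant (3). This is non-zero for suitable $y,y'$. So $\rho$ does not split over the fraction field of $\hat S$, and $\psi$ lies in $\Sigma$. Since $\psi$ specializes to $1$, it lies in some $T_f$. Its linear term is $\ell u_i$, which forces $f=f_i$. This proves the claim.

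For $j\ne1$, the character (2) for the pair $u_1,u_j$ is a ratio of two points of $T_{f_1}$, and also a ratio of two points of $T_{f_j}$. It is therefore torsion, and hence trivial. So at every $g$ the class $u_1$ is separated from $-(u_2+\dots+u_r)=u_1$. This contradicts Lemma 4.4, and Proposition 3.1 finishes the proof. $\square$

For a projective example, let $h:C_0\to E$ be a ramified double cover of an elliptic curve. Take the surface $h(x_1)+h(x_2)+h(x_3)=c$ in $C_0^3$ with $c$ general, as in [DPS2]. Its three projections are pencils, and the three pullbacks of any class in $H^1(E;\mathbb Q)$ add up to zero.

## 6. For completeness: the existence statements

Nothing in this section is needed for the obstructions above.

**Lemma 6.1.** *A space whose fundamental group is a finite product of free groups has an expansion.*

*Proof.* Send each free generator $x$ to $1+[x]$. Generators $x,y$ of different factors commute, so they define a map from a torus to the space. Pairing $[x][y]-[y][x]$ with $\nu\in N_2$ evaluates the cup product of $\nu$ on this torus, which gives $0$. Hence $[x]$ and $[y]$ commute in $A$. $\square$

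*Proof of Theorem 1(b).* If $N>3$, pass to a general three-dimensional subspace. This does not change the graph, and by the Zariski–Lefschetz theorem [HL] it does not change $G$. If $N<3$, multiply by a vector space. So we may compute $G$ as $\mathbb Z\times\pi_1(U)$, where $U$ is the complement of a line arrangement in $\mathbb{CP}^2$.

Fan [Fa] considers the graph obtained by joining the points of multiplicity at least $3$ on each line by a simple arc. He proves that if this graph has no cycle, then $\pi_1(U)$ is a finite product of free groups. His graph has the same first Betti number as $\Gamma(\mathcal L)$. So Lemma 6.1 applies to both $U$ and $M$. $\square$

Theorem 1(a) and Lemma 6.1 also recover the converse of Fan's theorem, due to [ELST].

**Proposition 6.2.** *Suppose that the cohomology $H^*$ of a space $X$ is finite-dimensional and vanishes above degree $2$. If $X$ has an expansion, it is formal.*

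*Proof.* We use two standard facts [Ke]. Over a field, a dga admits an $A_\infty$-quasi-isomorphism to a minimal $A_\infty$-structure on its cohomology. Also, $A_\infty$-quasi-isomorphic dgas are joined by a chain of ordinary quasi-isomorphisms.

Replace $C$ by the normalized cochains on the singular simplices whose vertices all lie at the base point. Then $C=k\oplus C^+$, with $C^+$ in positive degrees. Choose a minimal structure on $H^1\oplus H^2$ and an $A_\infty$-morphism to it from $C^+$ that induces the identity on cohomology.

Dually, the minimal structure is a continuous derivation $d$ of the completed tensor algebra $\hat{\mathcal T}(H_1\oplus H_2)$, with $H_1$ in degree $0$ and $H_2$ in degree $1$. It kills $H_1$, and for $r\in H_2$,
$$dr=q(r)+(\text{longer words in }H_1).$$
The cup product alone corresponds to the derivation $d_0$ with $d_0r=q(r)$. It is enough to conjugate $d$ to $d_0$.

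The expansion gives a twisting cochain $Z-1$ in $C^+$. Its image under the $A_\infty$-morphism is a Maurer–Cartan element of $H^1\otimes\hat A$. This amounts to a continuous algebra map $\hat{\mathcal T}(H_1)\to\hat A$ that kills $d(H_2)$ and has the identity as its linear part. Lift this map to an automorphism $\phi$ of $\hat{\mathcal T}(H_1)$.

For $r$ in a basis of $H_2$, the element $\phi(dr)-q(r)$ lies in the closed ideal generated by $q(H_2)$, and involves only words of length at least $3$. So it equals $d_0r'$ for some $r'$ of degree $1$ involving only words of length at least $2$. Setting $\phi(r)=r+r'$ extends $\phi$ to an automorphism with $\phi d=d_0\phi$. $\square$

The last construction uses the symmetries of the braid side, as in [BN].

**Proposition 6.3.** *For every $n$, the space $\mathrm{Conf}_n$ has an expansion of degree $p$.*

*Proof.* We may take $k=\mathbb F_p$. The group $\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q)$ acts on the profinite completion of $P_n$, through the Grothendieck–Teichmüller group [Dr]. On the abelianization it acts by the cyclotomic character. Choose an element $\theta$ whose cyclotomic character reduces to a generator $\lambda$ of $\mathbb F_p^\times$. It acts on the finite ring $kP_n/I^{p+1}$, and on $I^j/I^{j+1}$ it is multiplication by $\lambda^j$.

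The operator $\theta-\lambda$ is invertible on $I^2/I^p$. So each $t^{ij}$ has a lift $\tilde t^{ij}\in I/I^{p+1}$ with $\theta\tilde t^{ij}=\lambda\tilde t^{ij}$ modulo $I^p$.

Let $R$ be one of the quadratic relations of Example 2.3. Then $R(\tilde t)$ lies in $I^3/I^{p+1}$ and is killed by $\theta-\lambda^2$. This operator is invertible on $I^3/I^{p+1}$, since $\lambda^j\ne\lambda^2$ for $3\le j\le p$. Hence $R(\tilde t)=0$.

Thus $t^{ij}\mapsto\tilde t^{ij}$ defines an algebra map $A/A_{>p}\to kP_n/I^{p+1}$. It is an isomorphism by Example 2.3, and its inverse is the required expansion. $\square$

## References

[APS] A. Alekseev, M. Podkopaeva and P. Ševera, *On rational Drinfeld associators*, Selecta Math. **17** (2011).

[Ara] D. Arapura, *Geometry of cohomology support loci for local systems I*, J. Algebraic Geom. **6** (1997).

[Arn] V. I. Arnol'd, *The cohomology ring of the colored braid group*, Math. Notes **5** (1969).

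[BN] D. Bar-Natan, *On associators and the Grothendieck–Teichmuller group I*, Selecta Math. **4** (1998).

[BT] F. Bogomolov and Yu. Tschinkel, *Commuting elements in Galois groups of function fields*, in *Motives, polylogarithms and Hodge theory*, International Press, 2002.

[Br] E. Brieskorn, *Sur les groupes de tresses*, Séminaire Bourbaki 401, Lecture Notes in Math. **317** (1973).

[CH] J. Cirici and G. Horel, *Étale cohomology, purity and formality with torsion coefficients*, J. Topol. **15** (2022).

[DPS1] A. Dimca, Ş. Papadima and A. Suciu, *Topology and geometry of cohomology jump loci*, Duke Math. J. **148** (2009).

[DPS2] A. Dimca, Ş. Papadima and A. Suciu, *Non-finiteness properties of fundamental groups of smooth projective varieties*, J. Reine Angew. Math. **629** (2009).

[Dr] V. G. Drinfel'd, *On quasitriangular quasi-Hopf algebras and a group closely connected with $\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q)$*, Leningrad Math. J. **2** (1991).

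[ELST] M. Eliyahu, E. Liberman, M. Schaps and M. Teicher, *The characterization of a line arrangement whose fundamental group of the complement is a direct sum of free groups*, Algebr. Geom. Topol. **10** (2010).

[Fa] K.-M. Fan, *Direct product of free groups as the fundamental group of the complement of a union of lines*, Michigan Math. J. **44** (1997).

[GS] P. Gille and T. Szamuely, *Central simple algebras and Galois cohomology*, Cambridge University Press, 2006.

[GM] W. Goldman and J. Millson, *The deformation theory of representations of fundamental groups of compact Kähler manifolds*, Publ. Math. IHÉS **67** (1988).

[HL] H. Hamm and Lê D. T., *Un théorème de Zariski du type de Lefschetz*, Ann. Sci. École Norm. Sup. **6** (1973).

[HW] M. Hopkins and K. Wickelgren, *Splitting varieties for triple Massey products*, J. Pure Appl. Algebra **219** (2015).

[Hu] M. Hutchings, *Integration of singular braid invariants and graph cohomology*, Trans. Amer. Math. Soc. **350** (1998).

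[Ke] B. Keller, *Introduction to $A$-infinity algebras and modules*, Homology Homotopy Appl. **3** (2001).

[Ko] T. Kohno, *Série de Poincaré–Koszul associée aux groupes de tresses pures*, Invent. Math. **82** (1985).

[Ma] D. Matei, *Massey products of complex hypersurface complements*, Adv. Stud. Pure Math. **43** (2006).

[MS] A. Merkurjev and F. Scavia, *Non-formality of Galois cohomology modulo all primes*, Compositio Math. **161** (2025).

[Pa] Ş. Papadima, *The universal finite-type invariant for braids, with integer coefficients*, Topology Appl. **118** (2002).

[Po] L. Positselski, *Koszulity of cohomology $=$ $K(\pi,1)$-ness $+$ quasi-formality*, J. Algebra **483** (2017).

[Sa] P. Salvatore, *Non-formality of planar configuration spaces in characteristic 2*, Int. Math. Res. Not. (2020).
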